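\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}{Example}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}

\title{Calabi--Yau Fibrations on Fano Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Fano threefold with an anticanonical divisor has a pencil of rational surfaces or a pencil of K3 surfaces. Apart from one basket of singularities that is not known to occur, every Fano threefold has a rational fibration with fibers of Kodaira dimension at most zero. In each dimension $n\geq 4$ we exhibit a Fano variety with an anticanonical divisor whose rational fibrations all have fibers of general type.

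\medskip
\noindent Mathematics Subject Classification. 14E05, 14E30, 14D06, 14J28, 14J45.

\medskip
\noindent Keywords. Basket of singularities, K3 surface, Mobile log pair, Noether--Fano inequality, Solid Fano variety.
\end{abstract}

\maketitle

\part{Introduction.}

We work over the complex numbers, except in the first paragraph below and in Theorem~\ref{thm:surfaces}. A \emph{Fano variety} is a projective variety of Picard rank one with $\QQ$-factorial terminal singularities and ample anticanonical divisor.

\section{Introduction.}

Let $S$ be a del Pezzo surface over a field of characteristic zero. It need not be birational to a conic bundle over that field. However, $h^0(-K_S)=K_S^2+1\geq 2$, and a general anticanonical pencil consists of curves of genus one. This gives the following classical fact.

\begin{theorem}\label{thm:surfaces}
A geometrically rational surface over a field of characteristic zero is birational, over that field, to a fibration by curves of genus at most one.
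\end{theorem}

\begin{proof}
By \cite{Is}, it is birational to a conic bundle or to a del Pezzo surface.
\end{proof}

The corresponding problem in higher dimension asks whether every rationally connected variety has a rational fibration whose general fiber has Kodaira dimension at most zero. Here a \emph{rational fibration} is a dominant rational map $X\dashrightarrow B$ with irreducible general fiber and $0<\dim B<\dim X$. The minimal model program reduces the problem to the following varieties.

\begin{definition}
A Fano variety is \emph{solid} if it is not birational to a Mori fiber space over a base of positive dimension.
\end{definition}

Birationally rigid Fano varieties are solid. Among them are the general members of the $95$ families of weighted Fano threefold hypersurfaces (\cite{CPR}). Cheltsov and Park asked whether these are birational to K3 fibrations and proved that they are (\cite{CP06}, completed in \cite{CP09}). Their pencils of surfaces of Kodaira dimension zero are classified in \cite{CP09}, and several families were treated earlier by Ryder (\cite{Ry}). Threefolds whose anticanonical system moves were studied by Alexeev (\cite{Al}).

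To our knowledge, all earlier existence results use either explicit equations or a moving anticanonical divisor, and the problem has had no negative answer in any dimension. Three examples show why the anticanonical system is not enough.

\begin{example}
A general hypersurface of degree $36$ in $\PP(1,7,8,9,12)$ has a single anticanonical divisor and no elliptic fibration. Its only K3 pencils lie in $|-7K_X|$ and $|-8K_X|$ (\cite{CP06}, \cite{CP09}).
\end{example}

\begin{example}\label{ex:eight}
A general complete intersection of degrees $24$ and $30$ in $\PP(1,8,9,10,12,15)$ is birationally rigid (\cite{Ok}, family No.~85). It has $h^0(-kK_X)=1$ for $1\leq k\leq 7$.
\end{example}

\begin{example}
A general complete intersection of degrees $12$ and $14$ in $\PP(2,3,4,5,6,7)$ is a Fano threefold with $|-K_X|=\varnothing$.
\end{example}

Our results are the next three theorems. The first two require no equations and no generality assumption.

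\begin{theorem}\label{thm:K3}
Let $X$ be a solid Fano threefold with $|-K_X|\neq\varnothing$. Then $X$ is birational to a projective threefold $Y$ with $\QQ$-factorial terminal singularities such that $|-mK_Y|$ is a base-point-free pencil of K3 surfaces for some $m\leq 8$.
\end{theorem}

The bound on $m$ is attained in Example~\ref{ex:eight}, because the minimal model program leads from $Y$ back to $X$ and does not decrease $h^0(-mK)$.

\begin{theorem}\label{thm:CY}
Let $X$ be a solid Fano threefold with $|-4K_X|\neq\varnothing$. Then $X$ is birational to a projective threefold $Y$ with $\QQ$-factorial terminal singularities such that $-K_Y$ is semiample of Iitaka dimension $1$ or $2$. In particular, $X$ has a rational fibration with fibers of Kodaira dimension zero.
\end{theorem}

By a theorem of J.~A.~Chen and M.~Chen (\cite{CC}), the system $|-4K_X|$ can be empty only if $-K_X^3=\frac1{60}$ and the basket of $X$ is
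$$
B_0=\{2\times(1,2),\ 3\times(2,5),\ (1,3),\ (1,4)\}.
$$
We do not know whether such a threefold exists, and our method does not apply to it. This is the only case we leave open in dimension three. In every higher dimension the answer is negative.

\begin{theorem}\label{thm:high}
For $n\geq 4$, let $X\subset\PP(1,2,2,2,3,\dots,3,3n-3)$, with $n-3$ weights equal to $3$, be the hypersurface
$$
w^2=x_0^{6n-6}+x_1^{3n-3}+x_2^{3n-3}+x_3^{3n-3}+y_1^{2n-2}+\dots+y_{n-3}^{2n-2}.
$$
Then $X$ is a Fano variety of dimension $n$ with $|-K_X|\neq\varnothing$, and the general fiber of every rational fibration on $X$ is of general type.
\end{theorem}

\begin{corollary}\label{cor:main}
\begin{enumerate}
\item A rationally connected threefold with canonical singularities and an anticanonical divisor has a pencil whose general member is rational or birational to a K3 surface.
\item A uniruled threefold has a rational fibration with fibers of Kodaira dimension at most zero, unless it is birational to a Fano threefold with basket $B_0$.
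\item For every $n\geq4$ there is a rationally connected $n$-fold with no such fibration.
\end{enumerate}
\end{corollary}

\begin{proof}
A crepant terminalization and the minimal model program preserve the existence of an anticanonical divisor. A rationally connected del Pezzo fibration is a pencil of rational surfaces. On a conic bundle over a rational surface, the preimage of a pencil of rational curves is also such a pencil, by Tsen's theorem. Thus (1) and (2) follow from Theorems~\ref{thm:K3} and \ref{thm:CY}. Fano varieties are rationally connected (\cite{Zh}), so (3) follows from Theorem~\ref{thm:high}.
\end{proof}

Theorems~\ref{thm:K3} and \ref{thm:CY} rest on Lemma~\ref{lem:canonical} and Theorem~\ref{thm:descent}. We choose two pluri-anticanonical divisors whose degrees are so small that they cannot share a component on any Fano threefold birational to $X$. Solidity then forces their pencil to have canonical singularities. The Riemann--Roch formula supplies a divisor of discrepancy zero for this pencil. We extract it and repeat, until the anticanonical divisor defines a fibration.

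Several ingredients are due to others. The minimal model program for linear systems and Lemma~\ref{lem:Alexeev} are Alexeev's (\cite{Al}; the lemma is generalized in \cite{CJ}). Cheltsov and Park pass from a canonical pencil to a fibration by antiflips and log abundance in \cite{CP09}, and Lemma~\ref{lem:nef} uses this technique. Our basket computations follow the method of \cite{CC}. The cutting argument in Lemma~\ref{lem:mult} is a form of the isolating classes of \cite{CPR}.

\section{Preliminaries.}

We use the terminology of \cite{KM}. A linear system is \emph{mobile} if it has positive dimension and no fixed component. Let $\cM$ be a mobile system on a $\QQ$-factorial variety $Y$, let $c>0$ be rational, and let $E$ be a divisor over $Y$. Put
$$
a(E;Y,c\cM)=a(E,Y)-c\ord_E\cM,
$$
where $a(E,Y)$ is the discrepancy. The pair $(Y,c\cM)$ is \emph{terminal} (resp.\ \emph{canonical}) if this number is positive (resp.\ nonnegative) for all exceptional $E$.

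A canonical pair has only finitely many exceptional divisors of discrepancy zero, since they all lie on a resolution of the base locus of $\cM$. Replacing $\cM$ by the average of many general members turns it into a klt pair. So in dimension three we can run its minimal model program. A moving divisor is never contracted, and hence a terminal pair stays terminal.

The following form of the Noether--Fano inequality is known (compare \cite{Ch}, \cite{CP09}, \cite{Pu}).

\begin{theorem}\label{thm:NF}
Let $X$ be a Fano variety such that $(X,\frac1\mu\cM)$ is terminal for every mobile system $\cM\sim_\QQ-\mu K_X$. Then the general fiber of every rational fibration on $X$ is of general type.
\end{theorem}

\begin{proof}
Let $\cM$ be the transform of a very ample system on the base. Let $\pi\colon W\to X$ resolve both $X$ and the fibration, with exceptional divisors $E_i$. Then
$$
K_W+\tfrac1\mu\cM_W\sim_\QQ\sum a_iE_i,\qquad
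\pi^*(-K_X)\sim_\QQ\tfrac1\mu\cM_W+\sum m_iE_i,
$$
with all $a_i>0$. The system $\cM_W$ is trivial on a general fiber $F$. Hence $K_F-\epsilon\pi^*(-K_X)|_F$ is $\QQ$-effective for small rational $\epsilon>0$, and $K_F$ is big.
\end{proof}

In the rest of this section, $Y$ is a rationally connected projective threefold with $\QQ$-factorial terminal singularities. We write
$$
H=-K_Y,\qquad h_k=h^0(Y,kH),\qquad \chi_k=\chi(Y,kH).
$$
The basket of $Y$ (\cite{Re}) is a collection of points $Q=(b,r)$ of type $\frac1r(1,-1,b)$, where $0<b\leq r/2$ and $b$ is prime to $r$. We let $R$ be the largest index of a point of $Y$. It is the largest $r$ in the basket, or $1$ if the basket is empty.

A nonzero section $s$ of $kH$ is a rational section of $-kK$ on every birational model of $Y$. So it has an integer order $\nu_E(s)$ along each divisor $E$ over $Y$, and this order does not depend on $Y$. If $D$ is the divisor of $s$ on $Y$, then
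\begin{equation}\label{eq:nu}
\nu_E(s)=\ord_ED-k\,a(E,Y).
\end{equation}

\begin{lemma}\label{lem:lift}
Over a point $P\in Y$ of index $r\geq2$ there is a divisor $E$ with $a(E,Y)=1/r$. The condition $\nu_E(s)\geq0$ defines a subspace of $H^0(Y,kH)$ of codimension
\begin{enumerate}
\item $0$, if $k<r$;
\item at most $1$, if $k=r$;
\item at most $2$, if $r=3$ and $k=4$;
\item at most $1$, if $P$ contributes $(2,5)$ to the basket and $k=6$.
\end{enumerate}
\end{lemma}

\begin{proof}
The divisor $E$ exists by \cite{Ka}. If $k<r$, then \eqref{eq:nu} gives $\nu_E(s)>-1$. If $k=r$, then $kH$ is Cartier at $P$, and it suffices that $s$ vanish at $P$.

In (3) and (4) we use the classification in \cite{Mo}. The index one cover of $P$ is a hypersurface in $\mathbb C^4$, on which the cyclic group acts with weights $(1,-1,b,0)$. Local sections of $(r+1)H$ are the functions of weight $b$. Every coordinate has order at least $1/r$ along $E$. So a section without linear part has $\ord_E\geq2/r$, and therefore $\nu_E>-1$. Two coordinates have weight $b$ when $(b,r)=(1,3)$, and one does when $(b,r)=(2,5)$.
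\end{proof}

Let $G_r$ be the even $r$-periodic function with $G_r(x)=\frac{|x|}2-\frac{x^2}{2r}$ for $|x|\leq r$. It is subadditive and at most $r/8$. Near a singular point, every Weil divisor $D$ is linearly equivalent to a multiple of $H$. So each basket point gives a homomorphism $x_Q\colon\operatorname{Cl}(Y)\to\ZZ/r$ with $x_Q(H)=b$.

Apply Reid's Riemann--Roch formula to $D$ and to $D-H$, and use $H\cdot c_2+\sum(r-\frac1r)=24$ (\cite{Re}, 10.2 and 10.3). Subtracting gives
\begin{equation}\label{eq:delta}
\delta(D):=\chi(D)-\chi(D-H)=2+\tfrac12H\cdot D^2-\sum_QG_r\big(x_Q(D)\big).
\end{equation}
In particular, $\delta(-D)=\delta(D)$ and $\delta(0)=2$.

Let $a_Q(D)\in[0,r/2]$ be the distance from $x_Q(D)$ to $r\ZZ$. Put $z_+=\max(z,0)$ and $\lambda=H^3+\sum b^2/r$. Substitution in \eqref{eq:delta} gives
\begin{align}
\delta(D+H)+\delta(D-H)-2\delta(D)&=\lambda-\sum_Q\big(b-a_Q(D)\big)_+,\label{eq:second}\\
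\delta(2D)-4\delta(D)&=\sum_Qa_Q(D)-6.\label{eq:double}
\end{align}
Put $t_k=\sum_Q(b-a_Q(kH))_+$. The contributions to $t_k$ of the points with $r\leq8$ are listed in Part~\ref{part:table}. Taking $D=kH$ in \eqref{eq:second}, we get
\begin{equation}\label{eq:t}
\begin{gathered}
\lambda=\chi_2-3\chi_1+4,\qquad t_0=\lambda+6-2\chi_1,\\
t_k=\lambda-\chi_{k+1}+3\chi_k-3\chi_{k-1}+\chi_{k-2}\quad(k\geq2).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:small}
We have
$$
\begin{array}{ll}
\chi_1=\frac12H^3+3&\text{if }R=1,\\[2pt]
\chi_2=2H^3+\chi_1+2&\text{if }R\leq2,\\[2pt]
\chi_3=6H^3+2\chi_1+1&\text{if }R\leq3,\\[2pt]
\chi_4=12H^3+\chi_1+\chi_2+1&\text{if }R\leq4.
\end{array}
$$
\end{lemma}

\begin{proof}
In the four cases the basket contributes nothing to $\delta(H)$, to $\delta(2H)$, to $\delta(3H)+\delta(2H)-\delta(H)$, and to $\delta(4H)+\delta(3H)-\delta(H)$, respectively.
\end{proof}

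If $H$ is nef and big, then $\chi_k=h_k$ for $k\geq0$ by Kawamata--Viehweg vanishing.

\begin{theorem}\label{thm:CC}
Suppose that $H$ is nef and big.
\begin{enumerate}
\item We have $h_6\geq1$ and $h_8\geq2$.
\item If $h_4=0$, then the basket is $B_0$, $H^3=\frac1{60}$, and $h_3=0$.
\item If $h_2=h_3=0$ and $h_4>0$, then the basket is one of $B_1,\dots,B_5$ in Part~\ref{part:table}, and $h_6$ has the value given there.
\end{enumerate}
\end{theorem}

\begin{proof}
This is Theorem~1.1 together with Table~A in \cite{CC}.
\end{proof}

On a Fano threefold, define $\deg D$ by $D\equiv(\deg D)H$. Vanishing gives $\chi(D)=h^0(D)$ whenever $\deg D>-1$. Together with Serre duality, this gives
\begin{equation}\label{eq:Fano}
\delta(D)=
\begin{cases}
h^0(D)-h^0(D-H)&\text{if }\deg D>0,\\
0&\text{if }\deg D=0\text{ and }D\not\sim0.
\end{cases}
\end{equation}

\begin{lemma}[Alexeev]\label{lem:Alexeev}
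On a Fano threefold, let $H\sim A+B$, where $A$ and $B$ have positive degree. Then $h_1\geq h^0(A)+h^0(B)$.
\end{lemma}

\begin{proof}
By \eqref{eq:delta} and the subadditivity of $G_r$,
$$
\delta(H)-\delta(A)-\delta(B)+2\geq H\cdot A\cdot B>0.
$$
By \eqref{eq:Fano}, the left side equals $h_1+1-h^0(A)-h^0(B)$.
\end{proof}

\section{General results.}

Fix a solid Fano threefold $X$. A \emph{model} is a projective threefold with $\QQ$-factorial terminal singularities that is birational to $X$. By solidity, the minimal model program gives a birational contraction from every model to a Fano model. Sections of $kH$ remain regular under a birational contraction.

\begin{definition}
Let $d$ and $e$ be positive integers, and put $N=de$. A \emph{couple of type $(d,e)$} on a model consists of divisors $D\in|dH|$ and $D'\in|eH|$ with $eD\neq dD'$. Its \emph{pencil} is the pencil $\cP\subset|NH|$ spanned by $eD$ and $dD'$. The type $(d,e)$ is \emph{good} if some model carries a couple of this type, and if on every Fano model the two divisors of every such couple have no common component.
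\end{definition}

Let $s$ and $s'$ be sections defining $D$ and $D'$. The condition $eD\neq dD'$ says that the function $s^e/s'^d$ is not constant. So a birational contraction takes couples to couples. If $\cP$ is mobile on $Y$, then \eqref{eq:nu} gives
\begin{equation}\label{eq:disc}
a\big(E;Y,\tfrac1N\cP\big)=-\min\Big(\frac{\nu_E(s)}d,\frac{\nu_E(s')}e\Big).
\end{equation}

\begin{lemma}\label{lem:canonical}
Let $\cP$ be the pencil of a couple of good type on a model $Y$. Then $\cP$ is mobile and $(Y,\frac1N\cP)$ is canonical.
\end{lemma}

\begin{proof}
Write $\cP=\cM+F$, where $F$ is the fixed part. Resolve $Y$ and the base locus of $\cM$, and run the $(K+\frac1N\cM)$-minimal model program over $Y$. We obtain a model $g\colon Y_1\to Y$ such that $(Y_1,\frac1N\cM_1)$ is terminal and $K_{Y_1}+\frac1N\cM_1$ is $g$-nef. By the negativity lemma, $a(E;Y,\frac1N\cM)\leq0$ for each $g$-exceptional divisor $E$. By \eqref{eq:nu}, the sections $s$ and $s'$ are therefore regular on $Y_1$. The pencil of the resulting couple is $\cM_1+F_1$, where
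$$
F_1=g^*F-N\sum_Ea\big(E;Y,\tfrac1N\cM\big)E\geq0.
$$

Suppose that $F_1\neq0$. Then $K_{Y_1}+\frac1N\cM_1\sim_\QQ-\frac1NF_1$ is not pseudo-effective. Its minimal model program ends with a terminal Mori fiber space, which is a Fano model $X'$ because $X$ is solid. The image of $-F_1$ on $X'$ is anti-ample, so it is not zero. Hence the two divisors of the couple on $X'$ have a common component, which is impossible for a good type.

Therefore $F_1=0$. This means that $F=0$ and that $g$ is crepant for the pair, so the pair is canonical.
\end{proof}

\begin{lemma}\label{lem:nef}
Let $V$ be a $\QQ$-factorial projective threefold birational to $X$. Let $\cP\subset|-NK_V|$ be a mobile pencil such that $(V,\frac1N\cP)$ is canonical. Then there are a model $Y$ with $-K_Y$ semiample and a birational contraction $Y\dashrightarrow V$ such that, for all $k\geq0$,
$$
H^0(Y,-kK_Y)=H^0(V,-kK_V),\qquad h^1(Y,-kK_Y)\leq h^1(V,-kK_V).
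$$
\end{lemma}

\begin{proof}
For small $\epsilon>0$ the pair $(V,\frac{1+\epsilon}N\cP)$ is klt, and its log canonical divisor is $\QQ$-linearly equivalent to $-\epsilon K_V$. Since $\cP$ is mobile, its minimal model program consists of flips only. They are crepant for $(V,\frac1N\cP)$, so all the threefolds that occur have canonical singularities. On the last one $-K$ is nef, hence semiample by log abundance (\cite{KMM}).

Let $V\xrightarrow{\varphi}Z\xleftarrow{\varphi^+}V^+$ be one of the flips. Both morphisms are small, so $\cO(-kK_V)$ and $\cO(-kK_{V^+})$ have the same direct image $\mathcal F$ on $Z$. The divisor $-(k+1)K_{V^+}$ is $\varphi^+$-ample, so the higher direct images of $\cO(-kK_{V^+})$ vanish. The Leray spectral sequences give
$$
H^1(V^+,-kK_{V^+})=H^1(Z,\mathcal F)\hookrightarrow H^1(V,-kK_V).
$$

Let $Y$ be a crepant $\QQ$-factorial terminalization of the last threefold. By relative Kawamata--Viehweg vanishing, this step does not change the cohomology of $-kK$.
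\end{proof}

\begin{definition}
Fix a good type $(d,e)$ and a positive integer $r$. An exceptional divisor $E$ over a model $Y$ is \emph{admissible of index $r$} if $a(E,Y)=1/r$ and some couple of type $(d,e)$ on $Y$ satisfies $\nu_E(s)\geq0$ and $\nu_E(s')\geq0$.
\end{definition}

\begin{theorem}\label{thm:descent}
Let $(d,e)$ be a good type and let $r_0\geq1$ be an integer. There is a model $Y$ such that
\begin{enumerate}
\item $H=-K_Y$ is semiample and $Y$ carries a couple of type $(d,e)$;
\item $H^1(Y,kH)=0$ for $0\leq k<r_0$;
\item no divisor over $Y$ is admissible of index $r\geq r_0$.
\end{enumerate}
\end{theorem}

\begin{proof}
A Fano model $Y_0$ carrying a couple satisfies (1) and (2). Suppose that $Y_i$ satisfies (1) and (2), and that $E$ is admissible over $Y_i$ of index $r\geq r_0$. Let $\cP$ be the pencil of a couple that makes $E$ admissible. By Lemma~\ref{lem:canonical} and \eqref{eq:disc}, the pair $(Y_i,\frac1N\cP)$ is canonical and $E$ has discrepancy zero for it.

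By Corollary~1.4.3 in \cite{BCHM}, there is a projective birational morphism $g\colon V\to Y_i$, with $V$ $\QQ$-factorial, whose only exceptional divisor is $E$. The couple lifts to $V$, its pencil is mobile there, and $(V,\frac1N\cP)$ is canonical.

The divisor $-K_V=-g^*K_{Y_i}-\frac1rE$ is $g$-ample, so $\cO(-kK_V)$ has no higher direct images for $k\geq0$. For $0\leq k<r$, formula \eqref{eq:nu} applied to local sections gives $g_*\cO(-kK_V)=\cO(-kK_{Y_i})$. Hence $H^1(V,-kK_V)=0$ for $0\leq k<r_0$. Lemma~\ref{lem:nef} now gives a model $Y_{i+1}$ satisfying (1) and (2). It comes with a birational contraction $Y_{i+1}\dashrightarrow Y_i$ that contracts $E$.

Suppose that this process never stops. The spaces $H^0(Y_i,dH)$ and $H^0(Y_i,eH)$ decrease with $i$, so they are constant from some index $j$ on. Fix a couple on $Y_j$, with pencil $\cP$. It is a couple on every $Y_i$ with $i\geq j$, and its pencil is mobile there by Lemma~\ref{lem:canonical}. By \eqref{eq:disc}, every divisor on $Y_i$ that is exceptional over $Y_j$ has discrepancy zero for the canonical pair $(Y_j,\frac1N\cP)$. There are only finitely many such divisors, but $Y_i$ contains at least $i-j$ of them. This is a contradiction.
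\end{proof}

\section{Set-up.}

In Parts~\ref{part:with} and \ref{part:without} the solid Fano threefold $X$ stays fixed. The cases are distinguished by the largest values that $h_1$ and $h_2$ take on its models.

In each case we first find a good type $(d,e)$, and then take the model $Y$ of Theorem~\ref{thm:descent}. Since $Y$ carries a couple, the Iitaka dimension $\kappa(H)$ is positive. We show that if $\kappa(H)$ is too large, then there is an admissible divisor of index at least $r_0$, contrary to Theorem~\ref{thm:descent}(3).

We always have $r_0\leq e$ and $d\leq e$. By Lemma~\ref{lem:lift}(1), a point of index greater than $e$ gives an admissible divisor. Therefore on $Y$ we have
\begin{equation}\label{eq:R}
R\leq e.
\end{equation}

\part{Threefolds with an anticanonical divisor.}\label{part:with}

\section{Case $h_1\geq2$.}

We begin with a lemma that serves both cases of this part.

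\begin{lemma}\label{lem:K3}
Let $(1,m)$ be a good type, and let $Y$ be given by Theorem~\ref{thm:descent} with $r_0=m$. If $\kappa(H)=1$ and $h_{m-1}=1$, then $|mH|$ is a base-point-free pencil of K3 surfaces.
\end{lemma}

\begin{proof}
A multiple of $H$ defines a morphism with connected fibers onto a curve. The curve is $\PP^1$ because $Y$ is rationally connected. A general fiber $S$ is smooth, and $K_S\equiv0$.

The pencil of a couple is mobile, and its members are supported in fibers. So a general member $\Sigma\in|mH|$ of this pencil is a disjoint union of $j\geq1$ general fibers. We have $H^i(Y,K_Y)=0$ for $i\leq2$, and there is an exact sequence
$$
0\longrightarrow\cO_Y(K_Y)\longrightarrow\cO_Y\big((m-1)H\big)\longrightarrow\cO_\Sigma(K_\Sigma)\longrightarrow0.
$$
It gives $j\,p_g(S)=h_{m-1}=1$ and $j\,q(S)=h^1(Y,(m-1)H)=0$. Thus $j=1$ and $S$ is a K3 surface.
\end{proof}

\begin{proposition}\label{prop:two}
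Theorem~\ref{thm:K3} holds with $m=1$ if some model has $h_1\geq2$.
\end{proposition}

\begin{proof}
Suppose that a pencil in $|H|$ on a Fano model has a fixed component. Let $S$ be a component of a general member of its mobile part. Then $\deg S<1$, so $K+S$ is anti-ample, and $S$ is birationally ruled by adjunction. The surfaces $S$ are the fibers of a rational fibration. The minimal model program over its base gives a Mori fiber space over a base of positive dimension, contrary to solidity. Hence the type $(1,1)$ is good.

Take $Y$ from Theorem~\ref{thm:descent} with $r_0=1$. If $\kappa(H)\geq2$, then $H^2\not\equiv0$, so the two divisors of a couple contain a common curve. The threefold $Y$ is smooth at the generic point of this curve, and blowing it up gives an admissible divisor of index $1$. Therefore $\kappa(H)=1$, and Lemma~\ref{lem:K3} applies.
\end{proof}

\section{Case $h_1=1$.}

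Assume that $X$ has $h_1=1$ and that every model has $h_1\leq1$. Let $m$ be the least integer such that some model carries a couple of type $(1,m)$. Then $2\leq m\leq8$ by Theorem~\ref{thm:CC}. On a model with $h_1=1$ we have $h_k=1$ for $0\leq k<m$.

\begin{lemma}
The type $(1,m)$ is good.
\end{lemma}

\begin{proof}
Let $(D,D')$ be a couple on a Fano model. The divisor $D$ is prime by Lemma~\ref{lem:Alexeev}. If it is a component of $D'$, then $(D,D'-D)$ is a couple of type $(1,m-1)$, contrary to the choice of $m$.
\end{proof}

\begin{lemma}\label{lem:basket}
Let $Y$ be a model with $H^3\geq0$ and $R\leq8$. If $\chi_k=1$ for $1\leq k<R$, then $\chi_R\geq3$.
\end{lemma}

\begin{proof}
For $R\leq4$ this follows from Lemma~\ref{lem:small}. Suppose that $R\geq5$ and $\chi_R\leq2$. By \eqref{eq:t},
$$
\lambda=2,\qquad t_0=6,\qquad t_2=\dots=t_{R-2}=2,\qquad t_{R-1}=3-\chi_R\geq1.
$$
Let $n_r$ be the number of basket points $(1,r)$. Let $p,q,u,v$ be the numbers of points $(2,5)$, $(2,7)$, $(3,7)$, $(3,8)$, respectively. The values of $t_2$, $t_3$ and $t_0-t_2-t_3$ give
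$$
n_2=2-p-2u-v,\qquad n_3=2-p-q-u-2v,\qquad n_4+\dots+n_8+q=2.
$$
Consequently $t_4=2+(n_4+q)-(p+u+v)$ and
$$
H^3=2-\sum\frac{b^2}r=\frac13-\sum_{r\geq4}\frac{n_r}r-\frac{5q}{21}+\frac p{30}+\frac u{21}+\frac v{24}.
$$

If $R=5$, then $t_4\geq1$ gives $p\leq n_4+1$. So $H^3=-\frac1{15}-\frac{n_4}{20}+\frac p{30}<0$, which is impossible.

Hence $R\geq6$ and $t_4=2$. Put $j=n_4+q=p+u+v\leq2$. If $j=2$, then $H^3\leq\frac13-\frac{10}{21}+\frac2{21}<0$. If $j=0$, then $n_5=t_5$, which is at least $1$ for $R=6$ and equals $2$ for $R\geq7$. In both cases $H^3\leq\frac13-\frac15-\frac16<0$.

So $j=1$, and there is exactly one point $(1,l)$ with $l\geq5$. Then
$$
0\leq H^3\leq\frac13-\frac5{21}+\frac1{21}-\frac1l=\frac17-\frac1l.
$$
Thus $l\geq7$, and $t_6=n_2+n_3+v=2-q-u$.

If $R=7$, then equality holds in the last display. This forces $q=u=1$ and $t_6=0$, contrary to $t_{R-1}\geq1$. If $R=8$, then $t_6=2$ gives $q=u=0$, and so $H^3\leq\frac13-\frac14+\frac1{24}-\frac1l$. This forces $l=8$, $v=1$ and $p=0$. Then $t_7=0$, again contrary to $t_{R-1}\geq1$.
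\end{proof}

\begin{proposition}\label{prop:one}
Theorem~\ref{thm:K3} holds in the present case.
\end{proposition}

\begin{proof}
Take $Y$ from Theorem~\ref{thm:descent} with $r_0=m$. By Lemma~\ref{lem:K3}, it suffices to exclude $\kappa(H)\geq2$.

Suppose that $\kappa(H)\geq2$, and let $k\geq0$. Let $A\subset Y$ be a general, sufficiently ample surface. It is smooth, it misses the singular points of $Y$, and $H|_A$ is nef and big. In the exact sequence
$$
H^1\big(A,K_A+(k+1)H|_A\big)\longrightarrow H^2(Y,kH)\longrightarrow H^2(Y,kH+A),
$$
both outer terms vanish. Also $H^3(Y,kH)=0$ by duality. Hence $\chi_k=h_k-h^1(Y,kH)$. By Theorem~\ref{thm:descent}(2), we get $\chi_k=1$ for $0\leq k<m$, and $\chi_m\leq h_m$.

We have $R\leq m\leq8$ by \eqref{eq:R}. Lemma~\ref{lem:basket} gives $\chi_R\geq3$, so $R=m$ and $h_m\geq3$. Apply Lemma~\ref{lem:lift} to a point of index $m$. The section $s$ of $H$ has $\nu_E(s)\geq0$. The sections of $mH$ with $\nu_E\geq0$ form a space of dimension at least $2$, so one of them is not proportional to $s^m$. Thus $E$ is admissible of index $m$, which is a contradiction.
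\end{proof}

Propositions~\ref{prop:two} and \ref{prop:one} prove Theorem~\ref{thm:K3}.

\part{Threefolds without an anticanonical divisor.}\label{part:without}

We now prove Theorem~\ref{thm:CY}. If some model has $h_1>0$, then so does a Fano model, and Theorem~\ref{thm:K3} applies to it. So we assume that $h_1=0$ on every model. We use Theorem~\ref{thm:descent} with $r_0=1$, and we have to show that $H$ is not big on $Y$.

When $\chi_1=0$, we have $\lambda+6=t_0=\sum b$. Subtracting \eqref{eq:double} from \eqref{eq:second} then gives, for every Weil divisor $A$ on a Fano model,
\begin{equation}\label{eq:key}
\delta(A+H)+\delta(A-H)+2\delta(A)=\delta(2A)-\sum_Q\big(a_Q(A)-b\big)_+.
\end{equation}

\section{Case $h_1=0$, $h_2\geq2$.}

\begin{lemma}\label{lem:degree-one}
On a Fano threefold with $h_1=0$, let $F\neq0$ be an effective divisor with $\deg F\leq1$. Then $F\sim H+T$, where $T$ has order $2$ in the class group, and
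$$
h^0(kH+T)=h_k-(-1)^k\qquad(k\geq0).
$$
In particular, $h^0(F)=1$ and $h_2>0$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:Alexeev} gives $\deg F=1$. So $T=F-H$ is a nontrivial class of degree zero. By \eqref{eq:Fano} and \eqref{eq:key},
$$
h^0(H+T)+h^0(H-T)=\delta(2T)-\sum_Q\big(a_Q(T)-b\big)_+.
$$
The left side is positive, so $2T\sim0$ by \eqref{eq:Fano}. Then the left side is at least $2$ and $\delta(2T)=2$. Hence $a_Q(T)\leq b$ for all $Q$.

Each $a_Q(T)$ is $0$ or $r/2$. So it is nonzero only at points $(1,2)$, and by \eqref{eq:double} it is nonzero at exactly eight of them. Now \eqref{eq:delta} gives $\delta(kH+T)=\delta(kH)-2(-1)^k$. The formula follows by induction from $h^0(T)=0$.
\end{proof}

\begin{proposition}\label{prop:22}
Theorem~\ref{thm:CY} holds if some model has $h_2\geq2$.
\end{proposition}

\begin{proof}
Suppose that a pencil in $|2H|$ on a Fano model has a fixed component. By Lemma~\ref{lem:degree-one}, this component has degree at least $1$. Then the mobile part has degree at most $1$, and by the same lemma it cannot move. Hence the type $(2,2)$ is good.

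Suppose that $H$ is big on $Y$. By \eqref{eq:R} and Lemma~\ref{lem:small}, we have $R=2$ and $h_2=2H^3+2\geq3$. Lemma~\ref{lem:lift}(2) then gives an admissible divisor, which is a contradiction.
\end{proof}

\section{Case $h_1=0$, $h_2=1$.}

Assume that the largest value of $h_2$ on a model is $1$. Let $m$ be the least integer such that some model carries a couple of type $(2,m)$. Then $3\leq m\leq8$ by Theorem~\ref{thm:CC}.

Let $D\in|2H|$ and $D'\in|kH|$ on a model, with $k$ odd. If $2D'=kD$, then $D'-\frac{k-1}2D$ is a member of $|H|$, which is impossible. So $(D,D')$ is always a couple. It follows that on a model with $h_2=1$, and for $k<m$, we have $h_k=1$ if $k$ is even and $h_k=0$ if $k$ is odd.

\begin{lemma}
The type $(2,m)$ is good.
\end{lemma}

\begin{proof}
Let $(D,D')$ be a couple on a Fano model, with a common component $F$. If $D=F$, then $(D,D'-D)$ is a couple of type $(2,m-2)$, contrary to the choice of $m$.

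Otherwise Lemma~\ref{lem:degree-one} shows that $F\sim H+T$ and $D=2F$. Then $D'-F$ is a member of $|(m-1)H+T|$. By the same lemma, this system is empty if $m$ is odd, and it consists of the single divisor $(m-1)F$ if $m$ is even. So $D'=mF$, and $(D,D')$ is not a couple.
\end{proof}

\begin{proposition}\label{prop:2m}
Theorem~\ref{thm:CY} holds in the present case.
\end{proposition}

\begin{proof}
Suppose that $H$ is big on $Y$. We have $R\leq m\leq8$ by \eqref{eq:R}, and $R\geq3$ by Lemma~\ref{lem:small}.

If $R=3$, then $h_3=6H^3+1\geq2$, so $m=3$. If $R=4$, then $h_4=12H^3+2\geq3$, so $m=4$. In both cases Lemma~\ref{lem:lift}(1) and (2) give an admissible divisor.

Hence $R\geq5$, so that $h_3=0$ and $h_4=1$. By \eqref{eq:t},
$$
\lambda=5,\quad t_0=11,\quad t_2=9,\quad t_3=1,\quad t_4=9-h_5,\quad t_5=2+3h_5-h_6.
$$
The values of $t_0$, $t_2$ and $t_3$ leave the following baskets, where $l\geq4$:
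$$
\begin{array}{ll}
\{9\times(1,2),(2,7)\},&H^3=-\frac1{14};\\[2pt]
\{9\times(1,2),(1,3),(1,l)\},&H^3=\frac16-\frac1l;\\[2pt]
\{8\times(1,2),(2,5),(1,l)\},&H^3=\frac15-\frac1l;\\[2pt]
\{7\times(1,2),(3,7),(1,l)\},&H^3=\frac3{14}-\frac1l.
\end{array}
$$
The first is impossible because $H^3>0$. In the second, $l\geq7$, so $t_4=9$ and $t_5=0$. This gives $h_5=0$, $h_6=2$ and $m=6$. In the third and the fourth, $l\geq6$ and $l\geq5$, respectively, so $t_4=8$. This gives $h_5=1$ and $m=5$. In all three cases $m<R$, contrary to \eqref{eq:R}.
\end{proof}

\section{Case $h_1=h_2=0$.}

Assume that $h_2=0$ on every model.

\begin{lemma}\label{lem:degree-two}
On a Fano threefold with $h_2=0$, every nonzero effective divisor has degree at least $2$. If one has degree exactly $2$, then for some odd prime $p$ the indices $r$ in the basket that are divisible by $p$ add up to at least $16$.
\end{lemma}

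\begin{proof}
By Lemma~\ref{lem:degree-one}, no nonzero effective divisor has degree at most $1$. By \eqref{eq:Fano}, it follows that $\delta(A)=0$ for every class $A$ with $|\deg A|\leq1$ other than $0$ and $\pm H$.

Let $F\sim2H+T$ be effective, with $-1<\deg T\leq0$. Then $T\not\sim0$. Applying \eqref{eq:key} to $A=H+T$, we get
$$
h^0(2H+T)=\delta(2H+T)\leq\delta(2H+2T)\leq h^0(2H+2T).
$$
So $2H+2T$ is effective. Its degree is positive, hence greater than $1$, and we may repeat the argument. Thus $2H+2^jT$ is effective for all $j\geq0$. This forces $\deg T=0$ and $2^jT\not\sim0$ for all $j$.

A numerically trivial class on a Fano variety is torsion. So some multiple $T'$ of $T$ has odd prime order $p$. The equality $\delta(T')=0$ says that $\sum G_r(x_Q(T'))=2$. Each term is at most $r/8$, and it vanishes unless $p$ divides $r$.
\end{proof}

\begin{proposition}\label{prop:34}
Theorem~\ref{thm:CY} holds if some model has $h_3>0$.
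\end{proposition}

\begin{proof}
Some Fano model has $h_3>0$, and then it has $h_4>0$ by Theorem~\ref{thm:CC}(2). On any model, let $D\in|3H|$ and $D'\in|4H|$. The divisor $D'-D$ is not effective, so $(D,D')$ is a couple. On a Fano model, $D$ is prime by Lemma~\ref{lem:degree-two}, so it shares no component with $D'$. Hence the type $(3,4)$ is good.

Suppose that $H$ is big on $Y$. Then $R$ is $3$ or $4$, by \eqref{eq:R} and Lemma~\ref{lem:small}. If $R=4$, then $h_4=12H^3+1\geq2$. If $R=3$, then $h_3=6H^3+1\geq2$ and $h_4=2h_3-1\geq3$. In both cases Lemma~\ref{lem:lift} gives an admissible divisor, which is a contradiction.
\end{proof}

\begin{proposition}\label{prop:46}
Theorem~\ref{thm:CY} holds if $h_3=0$ on every model.
\end{proposition}

\begin{proof}
The threefold $X$ has $h_4>0$ by assumption and $h_6>0$ by Theorem~\ref{thm:CC}. On any model, let $D\in|4H|$ and $D'\in|6H|$. The divisor $D'-D$ is not effective, so $(D,D')$ is a couple.

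A Fano model with such a couple has one of the baskets $B_1,\dots,B_5$. In each of them, the indices divisible by a given odd prime add up to at most $14$. By Lemma~\ref{lem:degree-two}, every component of $D$ has degree greater than $2$, so $D$ is prime. Hence the type $(4,6)$ is good.

Suppose that $H$ is big on $Y$. Since $R\leq6$, Theorem~\ref{thm:CC}(3) shows that the basket is $B_5$ and that $h_6=2$. Lemma~\ref{lem:lift}(1) and (4) give an admissible divisor over the point of index $5$, which is a contradiction.
\end{proof}

Propositions~\ref{prop:22}, \ref{prop:2m}, \ref{prop:34} and \ref{prop:46} complete the proof of Theorem~\ref{thm:CY}.

\part{Fano varieties with fibrations of general type only.}

\section{Case $n\geq4$, hypersurface of degree $6n-6$ in $\PP(1,2,2,2,3,\dots,3,3n-3)$.}

Let $X$ be the hypersurface of Theorem~\ref{thm:high}. Write $x=(x_1,x_2,x_3)$ and $y=(y_1,\dots,y_{n-3})$. The hypersurface is quasismooth and well formed, and
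$$
H=-K_X=\cO_X(1),\qquad H^n=\frac1{4\cdot3^{n-3}}.
$$
Its singular locus is the disjoint union of two sets.
\begin{itemize}
\item The set $\Sigma=\{x_0=x=0\}$ has transversal type $\frac13(2,1,1,1)$ in the coordinates $x_0,x_1,x_2,x_3$.
\item The set $\Gamma$ is $\{x_0=y=w=0\}$ for even $n$ and $\{x_0=y=0\}$ for odd $n$. It has transversal type $\frac12(1,\dots,1)$. Its codimension is $3$ for $n=4,5$ and at least $5$ for $n\geq6$.
\end{itemize}
These singularities are terminal.

Let $Z=\{x_0=0\}\in|H|$. The affine cones over $X$ and $Z$ are hypersurfaces of dimension at least $4$ with an isolated singularity. So their coordinate rings are factorial (\cite{Gr}, XI, Corollaire~3.14). In particular, $\operatorname{Cl}(X)=\ZZ H$, and $X$ is a Fano variety.

Let $\cM\subset|\mu H|$ be a mobile system, and let $M_1$ and $M_2$ be general members. Near a point $P$, the variety $X$ is the quotient of a smooth chart by a cyclic group of order $r\leq3$. Multiplicities at $P$ are computed in this chart. The contribution of $P$ to an intersection number on $X$ is $1/r$ times the local intersection number in the chart.

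\begin{lemma}\label{lem:mult}
We have $\mult_P(M_1\cdot M_2)\leq\mu^2$ for every $P\in X$, and $\mult_P(M_1\cdot M_2)\leq\mu^2/2$ if $P\notin Z$.
\end{lemma}

\begin{proof}
There are homogeneous polynomials $f_1,\dots,f_n$, of degrees $d_1\leq\dots\leq d_n$, that vanish at $P$ and have finitely many common zeros on $X$. We choose them as follows.
\begin{itemize}
\item If $x_0\neq0$ at $P$, take $x_i-c_ix_0^2$ and $y_j-c'_jx_0^3$. Here $r=1$.
\item If $x_0=0$, $x\neq0$ and $y\neq0$, say $x_1y_1\neq0$, take $x_0$, two linear forms in $x$, $n-4$ linear forms in $y$, and $y_1^2-cx_1^3$. Here $r=1$.
\item If $x_0=0$ and $y=0$, take $x_0$, two linear forms in $x$, and all the $y_j$. Here $r\leq2$.
\item If $x_0=0$ and $x=0$, take $x_0,\dots,x_3$ and $n-4$ linear forms in $y$. Here $r=3$.
\end{itemize}
The product $r\,d_3\cdots d_n$ equals $2\cdot3^{n-3}$ in the first case. It is at most $4\cdot3^{n-3}$ in the other three.

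For $3\leq j\leq n$, let $T_j\in|6H|$ be a general member of the system spanned by $f_1^{6/d_1},\dots,f_j^{6/d_j}$. Then $\mult_PT_j\geq6/d_j$. The base locus of this system has codimension $j$, because $H$ is ample and the $f_i$ have finitely many common zeros. So $T_j$ contains no component of the cycle $M_1\cdot M_2\cdot T_3\cdots T_{j-1}$, which has codimension $j-1$. Therefore
$$
\frac1r\mult_P(M_1\cdot M_2)\prod_{j=3}^n\frac6{d_j}\leq M_1\cdot M_2\cdot T_3\cdots T_n=\frac{6^{n-2}\mu^2}{4\cdot3^{n-3}}.\qedhere
$$
\end{proof}

\begin{lemma}\label{lem:large}
If $a(E,X)>1$, then $\ord_E\cM<\mu\,a(E,X)$.
\end{lemma}

\begin{proof}
Let $P\in M_1\cap M_2$, and restrict the ideal of $M_1\cap M_2$ to a general smooth surface through $P$ in the chart. The restricted ideal has multiplicity at most $\mu^2$ by Lemma~\ref{lem:mult}. On a smooth surface, an ideal of finite colength and multiplicity $\ell$ has log canonical threshold at least $2/\sqrt\ell$ (\cite{Co}, Theorem~3.1; \cite{dFEM}). The threshold does not increase under restriction, by inversion of adjunction. So $\frac2\mu\cM$ is log canonical in every chart.

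The charts are \'etale over $X$ in codimension one, so $(X,\frac2\mu\cM)$ is log canonical. Hence $\ord_E\cM\leq\frac\mu2\big(a(E,X)+1\big)<\mu\,a(E,X)$.
\end{proof}

\begin{lemma}\label{lem:list}
An exceptional divisor $E$ over $X$ with $a(E,X)\leq1$ is one of the following:
\begin{enumerate}
\item the divisor obtained by blowing up a subvariety $S$ of codimension $2$, with discrepancy $1$;
\item the divisor of the weighted blow up of a component of $\Sigma$ with weights $\frac13(2,1,1,1)$, with discrepancy $\frac23$;
\item for $n=4$ or $5$, the divisor of the blow up of $\Gamma$, with discrepancy $\frac12$.
\end{enumerate}
\end{lemma}

\begin{proof}
Blowing up $\Gamma$ resolves $X$ along $\Gamma$. The discrepancy is $\frac12$ for $n=4,5$ and at least $\frac32$ otherwise. The weighted blow up of $\Sigma$ leaves singularities of transversal type $\frac12(1,1,1,1)$. Blowing these up gives a resolution $W$ of $X$, and the new divisors have discrepancy $\frac43$.

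The divisor $K_{W/X}$ is effective and contains every exceptional divisor of $W\to X$. A divisor $E$ that is exceptional over $W$ has $a(E,X)=a(E,W)+\ord_EK_{W/X}\geq1$. Equality holds only in case (1).
\end{proof}

\begin{lemma}\label{lem:three}
For the divisors of Lemma~\ref{lem:list} we have $\ord_E\cM<\mu\,a(E,X)$.
\end{lemma}

\begin{proof}
Assume that the inequality fails.

In case (1) we have $M_1\cdot M_2\geq\mu^2S$. So $S\subset Z$ by Lemma~\ref{lem:mult}, and $H^{n-2}\cdot S\leq H^n$. The coordinate ring of $Z$ is factorial and has no nonzero element of degree $1$. Thus $S$ is cut out on $Z$ by a polynomial of degree $k\geq2$. This gives $H^{n-2}\cdot S=kH^n$, a contradiction.

In case (2), take a point $P$ on the center of $E$. The equations of $M_1$ and $M_2$ have order at least $2\mu$ for the weights $(2,1,1,1)$. A general plane through $P$ in the chart has coordinates $x_0$ and $x_1$. The restricted equations have order at least $2\mu$ for the weights $(2,1)$. Hence $\mult_P(M_1\cdot M_2)\geq(2\mu)^2/2=2\mu^2$, contrary to Lemma~\ref{lem:mult}.

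In case (3) we have $\mult_P(M_1\cdot M_2)\geq\mu^2$ at every point $P\in\Gamma$. Let $L$ and $L'$ be general members of $|2H|$. The base locus of this system is $\Sigma$.

For $n=4$, let $T$ be a general member of the system spanned by $x_0^9$, $y_1^3$ and $w$. Its base locus is the curve $\Gamma$, and $\Sigma$ is finite. So $M_1\cap M_2\cap T\cap L$ is finite. It contains the nine points of $L\cap\Gamma$, and therefore
$$
\tfrac92\mu^2\leq M_1\cdot M_2\cdot T\cdot L=\tfrac32\mu^2.
$$

For $n=5$, let $T$ be a general member of the system spanned by $x_0^3$, $y_1$ and $y_2$. Its base locus is the surface $\Gamma$, and $T$ does not contain the irreducible curve $\Sigma$. So $M_1\cap M_2\cap T\cap L\cap L'$ is finite. It contains the two points of $L\cap L'\cap\Gamma$, and therefore
$$
\mu^2\leq M_1\cdot M_2\cdot T\cdot L\cdot L'=\tfrac13\mu^2.
$$
Both inequalities are false.
\end{proof}

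Lemmas~\ref{lem:large}, \ref{lem:list} and \ref{lem:three} give the following statement. Together with Theorem~\ref{thm:NF}, it proves Theorem~\ref{thm:high}.

\begin{proposition}
The pair $(X,\frac1\mu\cM)$ is terminal for every mobile system $\cM\subset|-\mu K_X|$.
\end{proposition}

\part{The Tables.}\label{part:table}

The first table gives the contribution of a basket point to $t_k$. A point $(1,r)$ contributes $1$ if $r$ divides $k$, and $0$ otherwise. The remaining points with $r\leq8$ contribute as follows.
$$
\begin{array}{|c|ccccccc|}
\hline
(b,r)&t_0&t_2&t_3&t_4&t_5&t_6&t_7\\
\hline
(2,5)&2&1&1&0&2&0&1\\
(2,7)&2&0&1&1&0&0&2\\
(3,7)&3&2&1&1&2&0&3\\
(3,8)&3&1&2&0&2&1&0\\
\hline
\end{array}
$$

The second table lists the baskets of Theorem~\ref{thm:CC}(3). They are Nos.~2--6 of Table~A in \cite{CC}.
$$
\begin{array}{|c|l|c|}
\hline
&\text{Basket}&h_6\\
\hline
B_1&5\times(1,2),\ 2\times(1,3),\ (2,7),\ (1,4)&1\\
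B_2&5\times(1,2),\ 2\times(1,3),\ (3,11)&1\\
B_3&5\times(1,2),\ (1,3),\ (3,10),\ (1,4)&1\\
B_4&5\times(1,2),\ (1,3),\ 2\times(2,7)&1\\
B_5&4\times(1,2),\ (2,5),\ 2\times(1,3),\ 2\times(1,4)&2\\
\hline
\end{array}
$$

\end{document}
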